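\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\cx}{\preceq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{The Distribution of Vector-Valued\\ Non-Commutative Rademacher Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to universal constants, the tail of the norm of a non-commutative Rademacher series with coefficients in any Banach space. The formula contains both Montgomery-Smith's theorem on scalar series and the Bernoulli theorem of Bednorz and Lata\l a. It comes from a comparison principle valid for every centred log-concave random vector $Z$: if the Laplace transform of $X$ is at most that of $Z$, then $X$ is dominated in convex order by a universal multiple of $Z$.
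\end{abstract}

\section{Introduction}

Let $r_n$ be independent random signs. A sum $\sum a_nr_n$ can be estimated by $\|a\|_1$, or by comparison with a Gaussian variable of variance $\|a\|_2^2$. Montgomery-Smith \cite{Mo1} showed that every estimate of its tail is a mixture of these two: the level exceeded with probability $e^{-t^2}$ is essentially
\[
K_{1,2}(a,t)=\inf\{\|a'\|_1+t\|a''\|_2:\ a=a'+a''\}.
\]
(We write $c$ for a positive universal constant that may change from line to line, and $A\approx B$ for $c^{-1}A\le B\le cA$.)

For coefficients $x_n$ in a Banach space, Dilworth and Montgomery-Smith \cite{DM} found the corresponding level to be
\[
\E\Bigl\|\sum x_nr_n\Bigr\|+\sup_{\|\phi\|\le1}K_{1,2}\bigl((\phi(x_n)),t\bigr).
\]
This leaves the expectation to be computed, which is much harder. For Gaussian series it is given by Talagrand's majorizing measure theorem \cite{Ta}. For signs it is given by the Bernoulli theorem of Bednorz and Lata\l a \cite{BL}: the index set splits into a part bounded in $\ell_1$ and a part on which the Gaussian process is bounded. New proofs have appeared in \cite{LZ} and \cite{BMM1}, and Hu, Wang and Wu \cite{HWW} have extended the theory to independent symmetric coordinates with log-concave tails.

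These theorems are closely tied to convex order. We write $X\cx Y$ if $\E\varphi(X)\le\E\varphi(Y)$ for every convex $\varphi$. Van Handel \cite{vH}, building on work of J.~Liu, proved that a subgaussian vector satisfies $X\cx cG$, where $G$ is standard Gaussian; see also \cite{ST}. A truncation principle in convex order is central to \cite{HWW}.

Less is known for dependent coordinates. Sudakov minoration has been obtained for unconditional log-concave vectors \cite{BMM2}. For all log-concave vectors, Zhang \cite{Zh} has proved Lata\l a's conjecture on weak and strong moments. Like the formula of \cite{DM}, his result describes the moments of a norm in terms of its expectation, and leaves the expectation itself undetermined.

\section{The Non-Commutative Rademacher Series}

Fix positive integers $d_n$, and let $\epsilon=(\epsilon_n)$ be independent Haar distributed orthogonal matrices of sizes $d_n$. For sequences of real $d_n\times d_n$ matrices put
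\[
\ip AB=\sum_n d_n\tr(A_n^*B_n).
\]
Let $s(A)$ list the singular values of all the $A_n$, those of $A_n$ being repeated $d_n$ times, and put $\|A\|_p=\|s(A)\|_p$. Let $\HH$ be the Hilbert space on which $\|A\|_2<\infty$. For $A\in\HH$, the variable $\ip A\epsilon$ has the law of the non-commutative Rademacher series $\sum d_n\tr(\epsilon_nA_n)$. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are dual, and
\begin{equation}\label{Kdual}
K_{1,2}(s(A),t)=\inf_{A=A'+A''}\bigl(\|A'\|_1+t\|A''\|_2\bigr)
=\sup\{\ip AY:\|Y\|_\infty\le1,\ \|Y\|_2\le t\}.
\end{equation}
We denote this number by $K_{1,2}(A,t)$.

Fig\`a-Talamanca and Rider \cite{FR} proved Khintchine's inequality for these series, and Marcus and Pisier \cite{MP} developed their vector-valued theory. The main theorem of \cite{Mo2} states that the tail of $\ip A\epsilon$ is described by $K_{1,2}(A,t)$, as in the commutative case.

We consider
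\[
S_T=\sup_{A\in T}|\ip A\epsilon|
\]
for a countable non-empty $T\subset\HH$. If the matrices $x_n$ have entries in a separable Banach space, the norm of $\sum d_n\tr(\epsilon_nx_n)$ is of this form: take $T=\{(\phi(x_n))_n\}$, where $\phi$ runs over a countable norming set.

Let $G=(G_n)$ be independent matrices with independent $N(0,1/d_n)$ entries, so that $\ip AG$ is $N(0,\|A\|_2^2)$. Put $g(T)=\E\sup_{A\in T}|\ip AG|$, a quantity which \cite{Ta} expresses through the Euclidean geometry of $T$. Define
\[
K(T,t)=\inf\Bigl\{\sup_{A\in T_1}\|A\|_1+g(T_2)+t\sup_{A\in T_2}\|A\|_2:\ T\subset T_1+T_2\Bigr\},
\]
the infimum being over countable sets. Here is our formula.

\begin{theorem}\label{main}
For $1\le p<\infty$ we have $\|S_T\|_p\approx K(T,\sqrt p)$, both sides being possibly infinite. If they are finite, then for all $t\ge1$,
\begin{itemize}
\item[\rm i)] $\Pr\bigl(S_T>c\,K(T,t)\bigr)\le e^{-t^2}$;
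\item[\rm ii)] $\Pr\bigl(S_T\ge c^{-1}K(T,t)\bigr)\ge e^{-ct^2}$.
\end{itemize}
The constants depend on none of $T$, $(d_n)$, $p$ and $t$.
\end{theorem}

If $T=\{A\}$ and $t\ge1$, then $K_{1,2}(A,t)\le K(T,t)\le2K_{1,2}(A,t)$, so we recover the theorem of \cite{Mo2}. Since $\sup_{T_2}\|A\|_2\le c\,g(T_2)$, the case $p=1$ is a non-commutative Bernoulli theorem.

\begin{corollary}\label{bern}
$\displaystyle \E S_T\approx\inf\Bigl\{\sup_{A\in T_1}\sum_nd_n\tr|A_n|+g(T_2):\ T\subset T_1+T_2\Bigr\}$.
\end{corollary}

When every $d_n=1$ this is the theorem of \cite{BL}. For unbounded $d_n$ the results quoted in Section~1 do not apply, because the law of a Haar matrix is neither a product nor invariant under changes of sign of single entries. We obtain Theorem~\ref{main} from a result that needs no such structure.

\begin{theorem}\label{comp}
Let $Z$ be a centred log-concave random vector in $\R^N$, and let $X$ be any random vector with
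\[
\E e^{\ip uX}\le\E e^{\ip uZ}\qquad\text{for all }u\in\R^N.
\]
Then $X\cx1458\,Z$.
\end{theorem}

For Gaussian $Z$ this is the theorem of \cite{vH}. The general case appears to be new. The hypothesis holds whenever $X$ and $Z$ are symmetric and $\E\ip uX^{2k}\le\E\ip uZ^{2k}$ for all $u$ and $k$. Thus weak domination by a symmetric log-concave vector implies domination of all moments of all norms; see \cite{La} for the origins of this question. For matrices it takes the following form.

\begin{corollary}\label{dom}
Let $X=(X_n)$ be a finite sequence of random matrices, not necessarily independent. If $\|X\|_\infty\le1$ and $\E e^{\ip AX}\le e^{\|A\|_2^2/2}$ for all $A$, then $X\cx c\,\epsilon$.
\end{corollary}

The proof has two parts. Part~I uses truncated Gaussian matrices to deduce Corollary~\ref{dom} and Theorem~\ref{main} from Theorem~\ref{comp}. Part~II proves Theorem~\ref{comp}. Neither part uses the theorems of \cite{Mo2}, \cite{BL} or \cite{Ta}, and we have not tried to optimize the constants.

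Part~II owes much to Zhang \cite{Zh}. The information budgets, and the interpolation and resampling in Lemma~\ref{budget}, come from his Proposition~2.2. His estimate loses a factor which depends on a relative entropy. We remove that loss by minimizing an entropy functional over all conditionings, an idea suggested by the proof of Marton's conjecture in \cite{GGMT}. The other new step is the martingale construction which adds up the gains from different scales. It plays the part of the growth condition in Talagrand's theory.

\section{The Proof of Theorem~\ref{main} --- Part I}

In this section we assume Theorem~\ref{comp}. Until the last proof there are only finitely many indices $n$, so $G$ is a standard Gaussian vector in the Euclidean space $\HH$.

For $\ell>0$, let $\pi_\ell(A)$ be obtained from $A$ by replacing each singular value $s$ by $\min(s,\ell)$. Then
\begin{equation}\label{huber}
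\min_{A=A'+A''}\bigl(\ell\|A'\|_1+\tfrac12\|A''\|_2^2\bigr)
=\max_{\|Y\|_\infty\le\ell}\bigl(\ip AY-\tfrac12\|Y\|_2^2\bigr),
\end{equation}
and both extrema are attained at $A''=Y=\pi_\ell(A)$. Indeed, every term on the left is at least every term on the right, and there is equality for this choice. In particular $\pi_\ell$ is the nearest point map onto $\{\|Y\|_\infty\le\ell\}$, so it is a contraction of $\HH$. Write $\theta(A)$ for the value of \eqref{huber} when $\ell=1$.

Let $Z=(Z_n)$ be independent matrices, where $Z_n$ has the law of $G_n$ conditioned on $\|G_n\|_\infty\le5$. Then $Z$ is symmetric and log-concave. The first lemma is a form of the comparison principles of \cite{MP}.

\begin{lemma}\label{easy}
We have $Z\cx5\epsilon$ and $\epsilon\cx\sqrt3\,G$.
\end{lemma}

\begin{proof}
A contraction is an average of orthogonal matrices. Hence $(\epsilon_nB_n)\cx\epsilon$ whenever $\|B\|_\infty\le1$ and $B$ is independent of $\epsilon$. Since $Z_n$ has the law of $\epsilon_n|Z_n|$ with independent factors, the first claim follows.

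Likewise $G_n$ has the law of $\epsilon_n|G_n|$, and $\E|G_n|$ is a multiple $c_n$ of the identity. So $(c_n\epsilon_n)\cx G$ by Jensen's inequality. We have $\E\tr|G_n|^2=d_n$ and $\E\tr|G_n|^4=2d_n+1\le3d_n$, so H\"older's inequality gives $c_n\ge1/\sqrt3$. The second claim follows from the first observation of the proof.
\end{proof}

\begin{lemma}\label{laplace}
For all $A$ we have $\theta(A)\le\log\E e^{40\ip AZ}$.
\end{lemma}

\begin{proof}
Both sides are sums over $n$, so we may consider one matrix. It is classical that $\E\|G\|_\infty\le2$ (see \cite{DS}), whence $\Pr(\|G\|_\infty\le4)\ge\frac12$. If $\|Y\|_\infty\le1$, then by translation and symmetry,
\begin{align*}
\E e^{\ip AZ}\ge\E\, e^{\ip AG}\chi_{\|G-Y\|_\infty\le4}
&=e^{\ip AY-\|Y\|_2^2/2}\,\E\, e^{\ip{A-Y}G}\chi_{\|G\|_\infty\le4}\\
&\ge\tfrac12e^{\ip AY-\|Y\|_2^2/2}.
\end{align*}
So $\E e^{\ip AZ}\ge\frac12e^{\theta(A)}$.

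The density of $Z$ is at most twice that of $G$. Hence $|\ip AZ|\ge\frac14\|A\|_2$ with probability at least $\frac12$, and by symmetry
\[
\E e^{\ip AZ}\ge1+\tfrac1{64}\|A\|_2^2\ge1+\tfrac1{32}\theta(A).
\]
Using the first bound when $\theta(A)\ge2$, and the second otherwise, we get $\log\E e^{\ip AZ}\ge\theta(A)/40$. Jensen's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dom}]
If $A=A'+A''$, then $\log\E e^{\ip AX}\le\|A'\|_1+\frac12\|A''\|_2^2$. Thus $\log\E e^{\ip AX}\le\theta(A)$. By Lemma~\ref{laplace} we may apply Theorem~\ref{comp} to $X$ and $40Z$. Then we use Lemma~\ref{easy}.
\end{proof}

Next we turn this domination into a decomposition of $T$.

\begin{lemma}\label{decomp}
If $T$ is finite, then $K(T,0)\le c\,\E S_T$.
\end{lemma}

\begin{proof}
We may assume $0\in T$. For $U=(U_A)_{A\in T}\in\HH^T$ let
\[
f(U)=\E\max_{A\in T}\bigl(\|U_A\|_1+\ip{A-U_A}G\bigr).
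\]
Put $T_1=\{U_A\}$ and $T_2=\{A-U_A\}$. Both $\max_{T_1}\|B\|_1$ and $\E\max_{T_2}\ip BG$ are at most $f(U)$. Since $-U_0\in T_2$ and $\|U_0\|_2\le\|U_0\|_1$,
\[
g(T_2)\le\E|\ip{U_0}G|+\E\max_{B,B'\in T_2}\ip{B-B'}G\le3f(U).
\]
Hence $K(T,0)\le4\inf f$.

Now $f(U)$ is the maximum of $\E(\|U_\tau\|_1+\ip{\tau-U_\tau}G)$ over random elements $\tau$ of $T$ coupled with $G$. This expression is convex and continuous in $U$. It is affine and weak* continuous in the functions $\Pr(\tau=A\mid G)$, which range over a weak* compact convex set. By the minimax theorem \cite{Si}, there is a $\tau$ such that, with $X=\E(G\mid\tau)$,
\[
\inf f=\E\ip\tau X+\inf_U\E\bigl(\|U_\tau\|_1-\ip{U_\tau}X\bigr).
\]
The last infimum is $0$ if $\|X\|_\infty\le1$ almost surely, and is $-\infty$ otherwise. As $f\ge0$, the first alternative holds. Also $X\cx G$, so Corollary~\ref{dom} applies to $X$. Therefore
\[
\inf f\le\E\max_{A\in T}|\ip AX|\le c\,\E S_T.\qedhere
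\]
\end{proof}

\begin{lemma}\label{scalar}
For $p\ge1$ we have $K_{1,2}(A,\sqrt p)\le c\,\|\ip A\epsilon\|_p$.
\end{lemma}

\begin{proof}
Let $Y$ attain the supremum in \eqref{Kdual} for $t=\sqrt p$. Let $X$ equal $Y$ and $-Y$ with probability $\frac12e^{-p}$ each, and $0$ otherwise. Since $e^{-p}p^k\le k!$ and $(2k)!\ge2^kk!^2$,
\[
\E e^{\ip BX}\le1+\sum_{k\ge1}\frac{e^{-p}p^k\|B\|_2^{2k}}{(2k)!}\le e^{\|B\|_2^2/2}.
\]
Corollary~\ref{dom} gives $e^{-1}\ip AY=\|\ip AX\|_p\le c\|\ip A\epsilon\|_p$.
\end{proof}

\begin{lemma}\label{addt}
If $T$ is finite and $t>0$, then $K(T,t)\le c\bigl(K(T,0)+\max_{A\in T}K_{1,2}(A,t)\bigr)$.
\end{lemma}

\begin{proof}
Let $T\subset T_1+T_2$. Discarding unused points, we may assume $T_2\subset T-T_1$. Then
\[
\kappa:=\sup_{B\in T_2}K_{1,2}(B,t)\le\max_{A\in T}K_{1,2}(A,t)+\sup_{A\in T_1}\|A\|_1.
\]
We may suppose $0<\kappa<\infty$. Put $\ell=\kappa/t^2$. By \eqref{huber}, each $B\in T_2$ satisfies
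\[
\ell\|B-\pi_\ell B\|_1+\tfrac12\|\pi_\ell B\|_2^2\le\ell\kappa+\frac{\kappa^2}{2t^2}=\tfrac32\ell\kappa.
\]
So $\|B-\pi_\ell B\|_1\le\frac32\kappa$ and $t\|\pi_\ell B\|_2\le\sqrt3\,\kappa$. Since $\pi_\ell$ is a contraction fixing $0$, the Sudakov--Fernique inequality \cite[Chapter~3]{LT} gives $g(\pi_\ell T_2)\le2g(T_2)$. Now use the inclusion
\[
T\subset\bigl(T_1+\{B-\pi_\ell B:B\in T_2\}\bigr)+\pi_\ell T_2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We now allow infinite sequences. If $T\subset T_1+T_2$, then $S_T\le\sup_{T_1}\|A\|_1+S_{T_2}$. Lemma~\ref{easy}, applied to finite subsets and partial sums, and Gaussian concentration give
\[
\|S_{T_2}\|_p\le\sqrt3\,\Bigl\|\sup_{A\in T_2}|\ip AG|\Bigr\|_p\le c\Bigl(g(T_2)+\sqrt p\sup_{A\in T_2}\|A\|_2\Bigr).
\]
Thus $\|S_T\|_p\le cK(T,\sqrt p)$.

For the converse, suppose $\|S_T\|_p<\infty$. Let $T^{(m)}$ consist of the first $m$ elements of $T$, with all but their first $m$ matrices replaced by zero. Lemmas~\ref{decomp}--\ref{addt} and Jensen's inequality give
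\[
K(T^{(m)},\sqrt p)\le c\|S_{T^{(m)}}\|_p\le c\|S_T\|_p.
\]
Choose decompositions that witness this, and pass to a subsequence along which every matrix in the decomposition of every element converges. The limit is a decomposition of $T$. The bounds on $\|\cdot\|_1$ and $\|\cdot\|_2$ persist by Fatou's lemma. The bound on $g$ persists for finitely many elements and finitely many matrices, because deleting either cannot increase $g$. It then holds in general by exhaustion. So $K(T,\sqrt p)\le c\|S_T\|_p$.

Finally, put $p=t^2$. Markov's inequality gives (i). Since $K(T,\sqrt{2p})\le\sqrt2K(T,\sqrt p)$, we have $\|S_T\|_{2p}\le c\|S_T\|_p$. Unless $S_T=0$, the Paley--Zygmund inequality gives
\[
\Pr\bigl(S_T\ge\tfrac12\|S_T\|_p\bigr)\ge(1-2^{-p})^2\bigl(\|S_T\|_p/\|S_T\|_{2p}\bigr)^{2p}\ge e^{-cp}.
\]
This proves (ii).
\end{proof}

\section{The Proof of Theorem~\ref{main} --- Part II}

It remains to prove Theorem~\ref{comp}. Let $\mu$ be the law of $Z$. Until the final step we assume that $\mu$ has a density and is supported in the ball of radius $\varrho$ about $0$.

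Write $D(\alpha)$ for the entropy of a probability measure $\alpha$ relative to $\mu$, and $D(U)$ for that of the law of $U$. The functional $D$ is weakly lower semicontinuous. A \emph{label} is a random variable with finitely many values. If $L$ is a label, the mutual information $I(L;U)$ is at most the Shannon entropy $H(L)$, and
\begin{equation}\label{chain}
\sum_l\Pr(L=l)\,D(U\mid L=l)=D(U)+I(L;U).
\end{equation}
We use the chain rule and the data processing inequality for $I$ freely. By Pinsker's inequality, if $|U|\le\varrho$ and $|a_l|\le1$, then
\begin{equation}\label{pinsker}
\E\ip{a_L}{U-\E U}\le\varrho\sqrt{2I(L;U)}.
\end{equation}
We also need Strassen's theorem \cite{St}: for integrable vectors, $U\cx V$ if and only if they can be coupled so that $\E(V\mid U)=U$. To verify $U\cx V$ it is enough to test maxima of finitely many affine functions.

Log-concavity enters only through McCann's displacement convexity \cite{Mc}.

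\begin{theorem}\label{mccann}
Let $\beta_1,\dots,\beta_k$ have finite entropy $D$, and let $p_y>0$ sum to $1$. Then there is a coupling $V_y\sim\beta_y$ such that $D(\sum p_yV_y)\le\sum p_yD(\beta_y)$.
\end{theorem}

For $k=2$ see \cite[Section~9.4]{AGS} or \cite[Lemma~2.1]{Zh}. The general case follows by induction, gluing the couplings.

For $\alpha,\beta$ of finite entropy, let $m(\alpha,\beta)$ be the minimum of $D(\frac12(U+V))$ over couplings $U\sim\alpha$, $V\sim\beta$. It is attained, by compactness. Put
\[
\Phi(\alpha,\beta)=\tfrac43\bigl(D(\alpha)+D(\beta)\bigr)-2m(\alpha,\beta).
\]
By Theorem~\ref{mccann},
\begin{equation}\label{Phi}
\tfrac13\bigl(D(\alpha)+D(\beta)\bigr)\le\Phi(\alpha,\beta)\le\tfrac43\bigl(D(\alpha)+D(\beta)\bigr).
\end{equation}
A \emph{splitting} of $(\alpha,\beta)$ is a finite family $(p_y,\alpha_y,\beta_y)$ of positive weights and probability measures with $\sum p_y\alpha_y=\alpha$ and $\sum p_y\beta_y=\beta$. The pieces have finite entropy by \eqref{chain}. Define
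\[
\Phi^*(\alpha,\beta)=\inf_{\text{splittings}}\sum p_y\Phi(\alpha_y,\beta_y),\qquad
\Delta(\alpha,\beta)=\Phi(\alpha,\beta)-\Phi^*(\alpha,\beta)\ge0.
\]

We first show that if $\Delta(\alpha,\beta)$ is small, then the centred versions of $\alpha$ and $\beta$ are almost comparable in convex order. Fix the law of a label $L$ and vectors $a_l$ with $|a_l|\le1$. For $0\le h\le\infty$ let
\[
R_\alpha(h)=\sup\{\E\ip{a_L}U:\ U\sim\alpha,\ I(L;U)\le h\},
\]
the supremum being over couplings. This function is non-decreasing, is constant for $h\ge H(L)$, and has $R_\alpha(0)=\ip{\E a_L}{\E U}$.

\begin{lemma}\label{budget}
If $h''\ge\frac23(h+h')+\frac12\Delta(\alpha,\beta)$, then
\[
R_\alpha(h)+R_\beta(h')\le R_\alpha(h'')+R_\beta(h'').
\]
\end{lemma}

\begin{proof}
Couple $L$ with $U\sim\alpha$ and with $V\sim\beta$ so that $I(L;U)\le h$ and $I(L;V)\le h'$. The conditional laws form a splitting $(p_l,\alpha_l,\beta_l)$. Given $L=l$, couple $U$ and $V$ so as to attain $m(\alpha_l,\beta_l)$, and let $M=\frac12(U+V)$. By \eqref{chain},
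\[
\sum p_l\,m(\alpha_l,\beta_l)=D(M)+I(L;M)\ge m(\alpha,\beta)+I(L;M).
\]
Applying \eqref{chain} also to $U$ and $V$, we find
\[
-\Delta(\alpha,\beta)\le\sum p_l\Phi(\alpha_l,\beta_l)-\Phi(\alpha,\beta)\le\tfrac43(h+h')-2I(L;M).
\]
So $I(L;M)\le h''$.

Draw $L'$ from the conditional law of $L$ given $M$, conditionally independently of $(U,V)$. Then $(L',M)$ has the law of $(L,M)$. By data processing, both $I(L';U)$ and $I(L';V)$ are at most $h''$. Hence
\[
\E\ip{a_L}U+\E\ip{a_L}V=2\E\ip{a_L}M=2\E\ip{a_{L'}}M\le R_\alpha(h'')+R_\beta(h'').\qedhere
\]
\end{proof}

\begin{lemma}\label{stable}
Let $U\sim\alpha$ and $V\sim\beta$. If $\varphi(x)=\max_l(\ip{a_l}x+b_l)$ is a finite maximum with $|a_l|\le1$, then
\[
\E\varphi(V-\E V)\le\E\varphi\bigl(9(U-\E U)\bigr)+\varrho\sqrt{20\,\Delta(\alpha,\beta)}.
\]
\end{lemma}

\begin{proof}
Let $L$ be the first index attaining the maximum at $V-\E V$, and use its law to define $R_\alpha$ and $R_\beta$. Fix $\eta>\Delta(\alpha,\beta)$. Let $h_i=(4/5)^ih_0$, where $h_0\ge\max(H(L),10\eta)$. If $h_i\ge10\eta$, then
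\[
\tfrac23\bigl(\tfrac18h_i+h_i\bigr)+\tfrac12\eta\le h_{i+1}.
\]
Since $h_{i+10}\le h_i/8$, Lemma~\ref{budget} gives
\[
R_\beta(h_i)-R_\beta(h_{i+1})\le R_\alpha(h_{i+1})-R_\alpha(h_{i+10}).
\]
Sum over all $i$ with $h_i\ge10\eta$. Each increment of $R_\alpha$ between consecutive $h_i$ is counted at most nine times. So
\[
R_\beta(\infty)-R_\beta(10\eta)\le9\bigl(R_\alpha(\infty)-R_\alpha(0)\bigr).
\]
By \eqref{pinsker}, $R_\beta(10\eta)-R_\beta(0)\le\varrho\sqrt{20\eta}$. Finally,
\begin{align*}
\E\varphi(V-\E V)&\le\E b_L+R_\beta(\infty)-R_\beta(0),\\
\E\varphi\bigl(9(U-\E U)\bigr)&\ge\E b_L+9\bigl(R_\alpha(\infty)-R_\alpha(0)\bigr).
\end{align*}
Combine these inequalities and let $\eta$ decrease to $\Delta(\alpha,\beta)$.
\end{proof}

Let $\Lambda(u)=\log\E e^{\ip uZ}$ and $\Lambda^*(x)=\sup_u(\ip ux-\Lambda(u))$. The next result says that any measure of small entropy can, in effect, be translated to a prescribed point at a small cost in entropy.

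\begin{proposition}\label{shift}
Suppose that $D(U)$ and $\Lambda^*(x)$ are finite. Then there is a random vector $W$ with mean $x$ such that
\[
D(W)\le4\bigl(D(U)+\Lambda^*(x)\bigr)\qquad\text{and}\qquad W-x\cx9(U-\E U).
\]
\end{proposition}

\begin{proof}
The point $x$ is interior to the support of $\mu$. Otherwise $\ip u{Z-x}<0$ almost surely for some $u$, and large multiples of $u$ give $\Lambda^*(x)=\infty$. Hence the supremum defining $\Lambda^*(x)$ is attained at some $u$. The measure $d\beta(z)=e^{\ip uz-\Lambda(u)}d\mu(z)$ then has mean $x$ and $D(\beta)=\Lambda^*(x)$. Let $\alpha$ be the law of $U$.

Given $\delta>0$, choose a splitting with
\[
\sum p_y\Phi(\alpha_y,\beta_y)\le\min\bigl\{\Phi(\alpha,\beta),\ \Phi^*(\alpha,\beta)+\delta\bigr\}.
\]
Splittings of the pieces combine into a splitting of $(\alpha,\beta)$. So $\sum p_y\Phi^*(\alpha_y,\beta_y)\ge\Phi^*(\alpha,\beta)$, and consequently
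\[
\sum p_y\Delta(\alpha_y,\beta_y)\le\delta.
\]
By \eqref{Phi}, $\sum p_yD(\beta_y)\le4(D(\alpha)+D(\beta))$. Couple $V_y\sim\beta_y$ as in Theorem~\ref{mccann}, and let $W_\delta=\sum p_yV_y$. It has mean $x$ and satisfies the required entropy bound.

Let $U_y\sim\alpha_y$. Since $\sum p_y(\E U_y-\E U)=0$, we may write
\[
W_\delta-x=\sum p_y\bigl(V_y-\E V_y+9(\E U_y-\E U)\bigr).
\]
Let $\varphi$ be as in Lemma~\ref{stable}. Use convexity, and then apply that lemma to each pair $(\alpha_y,\beta_y)$ and a translate of $\varphi$. This gives
\begin{align*}
\E\varphi(W_\delta-x)&\le\sum p_y\Bigl(\E\varphi\bigl(9(U_y-\E U)\bigr)+\varrho\sqrt{20\Delta(\alpha_y,\beta_y)}\Bigr)\\
&\le\E\varphi\bigl(9(U-\E U)\bigr)+\varrho\sqrt{20\delta}.
\end{align*}
Any weak limit point of $W_\delta$ as $\delta\to0$ has the required properties.
\end{proof}

\noindent\emph{Remark.} Take $U=Z$, any norm, and $\Lambda^*(x)\le p$. Then $\|W-x\|\le18\E\|Z\|$ with probability at least $\frac12$, and $D(W)\le4p$. So the ball of that radius about $x$ has $\mu$-measure at least $\frac14e^{-8p}$. Hence $\{\Lambda^*\le p\}$ is covered by at most $4e^{8p}$ balls of radius $36\E\|Z\|$. This is a dual Sudakov inequality of the kind conjectured in \cite{MMP}.

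\medskip
Now let $X$ satisfy the hypothesis of Theorem~\ref{comp} and take finitely many values. Note that $\E X=0$. Let $\tau$ be a vector-valued function of $X$. Our aim is to couple $X$ with $Z$ so that $\E\ip\tau Z$ is at least a fixed fraction of $\E\ip\tau X$.

For a random variable $J$ jointly distributed with $X$, put
\[
X_J=\E(X\mid J),\qquad\tau_J=\E(\tau\mid J),\qquad P(J)=\E\ip{\tau_J}{X_J}.
\]
We regard $X_J$ and $\tau_J$ as fixed functions of the value of $J$. We say that $J'$ \emph{refines} $J$ if $J$ is a function of $J'$. For a label $J$ with $I(J;X)\le h$, let
\[
\Pi(J,h)=\sup\{P(J'):\ J'\text{ is a label refining }J,\ I(J';X)\le h\}.
\]

The hypothesis on $X$ is used only in the following way. By the variational formula for entropy, $\ip u{\E(X\mid L=l)}-\log\E e^{\ip uX}$ is at most the entropy of the law of $X$ given $L=l$, relative to the law of $X$. We may replace $\log\E e^{\ip uX}$ by the larger $\Lambda(u)$. Taking the supremum over $u$ and averaging over $l$ gives, for every label $L$,
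\begin{equation}\label{DV}
\E\Lambda^*(X_L)\le I(L;X).
\end{equation}

\begin{lemma}\label{step}
Let $J$ and $L$ be labels such that $L$ refines $J$, $I(J;X)\le h$ and $I(L;X)\le81h$. Suppose that $J$ is coupled with $Z$ so that $I(J;Z)\le h$. Then $L$ can be coupled with some $Z'\sim\mu$ so that $I(L;Z')\le9h$ and
\[
\E\ip{\tau_L}{Z'}\ge\E\ip{\tau_J}Z+\tfrac1{729}\bigl(P(L)-\Pi(J,9h)\bigr).
\]
\end{lemma}

\begin{proof}
Write $Z_J=\E(Z\mid J)$. For each value $l$ of $L$, with corresponding value $j$ of $J$, apply Proposition~\ref{shift} to the law of $Z$ given $J=j$ and the point $\E(X\mid L=l)/81$. Draw $W$ from the resulting law when $L=l$, conditionally independently of $X$. Put
\[
N=W-X_L/81,
\]
so that $\E(N\mid L)=0$.

Since $\Lambda^*$ is convex and vanishes at $0$, we have $\Lambda^*(x/81)\le\Lambda^*(x)/81$. Thus \eqref{chain} and \eqref{DV} give
\begin{equation}\label{info}
I(L;W\mid J)\le I(L;W)\le4\bigl(I(J;Z)+\tfrac1{81}I(L;X)\bigr)\le8h.
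\end{equation}
By data processing, $I((J,W);X)\le I(J;X)+I(L;W\mid J)\le9h$. Approximating $W$ by increasing finite partitions, and using martingale convergence, we obtain
\begin{equation}\label{PW}
P((J,W))\le\Pi(J,9h).
\end{equation}

We now add two more variables. First draw $L'$ from the conditional law of $L$ given $(J,W)$, conditionally independently of everything else. Then $(L',J,W)$ has the law of $(L,J,W)$.

Next, given $J=j$, the law of $N$ is a mixture of laws each dominated by that of $9(Z-Z_J)$ given $J=j$. So it is dominated too. By Strassen's theorem we can draw $Z'$ given $(J,N)$, conditionally independently of everything else, so that $(J,Z')$ has the law of $(J,Z)$ and
\[
9\,\E(Z'-Z_J\mid J,N)=N.
\]
Given $J$, the variables $L',W,N,Z'$ form a Markov chain. Therefore, by \eqref{info},
\[
I(L';Z')=I(J;Z')+I(L';Z'\mid J)\le h+I(L';W\mid J)\le9h.
\]

It remains to compute the gain. Write $\tau_{L'}$ for the function $\tau_L$ evaluated at $L'$. We have
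\[
\E\ip{\tau_{L'}}W=\E\ip{\tau_L}W=\tfrac1{81}P(L).
\]
The labels $L$ and $L'$ are independent and identically distributed given $(J,W)$, and $X$ is independent of $W$ given $L$. Hence
\[
\E\ip{\tau_{L'}}{X_L}=\E\bigl\langle\E(\tau_L\mid J,W),\E(X_L\mid J,W)\bigr\rangle=P((J,W)).
\]
Also $\E\ip{\tau_{L'}}{Z_J}=\E\ip{\tau_J}Z$. Altogether,
\[
9\bigl(\E\ip{\tau_{L'}}{Z'}-\E\ip{\tau_J}Z\bigr)=\E\ip{\tau_{L'}}N=\tfrac1{81}\bigl(P(L)-P((J,W))\bigr).
\]
By \eqref{PW}, the pair $(L',Z')$ is the coupling we want.
\end{proof}

We can now assemble the proof.

\begin{proof}[Proof of Theorem~\ref{comp}]
Suppose first that $\mu$ and $X$ are as above. Let $\varphi(x)=\max_l(\ip{a_l}x+b_l)$ be a finite maximum. Let $(\tau,b)$ be the first pair $(a_l,b_l)$ attaining the maximum at $X$. Then $\E\varphi(X)=\E\ip\tau X+\E b$.

Fix $\delta>0$, and let $J_{-1}=J_0$ be a constant label, so that $P(J_0)=0$. By Pinsker's inequality there is $h_0>0$ with $\Pi(J_{-1},h_0)\le\delta$. Put $h_k=9^kh_0$ for $k\ge-1$. For $k\ge1$, choose a label $J_k$ refining $J_{k-1}$ with
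\[
I(J_k;X)\le h_k,\qquad P(J_k)\ge\Pi(J_{k-1},h_k)-2^{-k}\delta.
\]
The second inequality holds for $k=0$ as well. Take $n\ge1$ with $h_n\ge H(X)$. The label $(J_{n-1},X)$ is admissible at step $n$, so $P(J_n)\ge\E\ip\tau X-\delta$.

We couple each $J_k$ with a vector $Z^{(k)}\sim\mu$ so that $I(J_k;Z^{(k)})\le h_k$, and we write $Q_k=\E\ip{\tau_{J_k}}{Z^{(k)}}$. There is nothing to do for $k=-1,0$, and $Q_{-1}=Q_0=0$. For $k\ge1$, apply Lemma~\ref{step} with $J=J_{k-2}$, $L=J_k$ and $h=h_{k-2}$. It provides a coupling with
\[
729\,(Q_k-Q_{k-2})\ge P(J_k)-\Pi(J_{k-2},h_{k-1})\ge P(J_k)-P(J_{k-1})-2^{1-k}\delta.
\]
Summing over $1\le k\le n$ gives
\[
729\,(Q_n+Q_{n-1})\ge\E\ip\tau X-3\delta.
\]
So $1458\,Q_k\ge\E\ip\tau X-3\delta$ for $k=n$ or $k=n-1$. Couple $X$ and $Z^{(k)}$ conditionally independently given $J_k$. Then $\E\ip\tau{Z^{(k)}}=Q_k$, and
\[
\E\varphi(1458\,Z)\ge1458\,Q_k+\E b\ge\E\varphi(X)-3\delta.
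\]
Letting $\delta\to0$ settles this case.

Finally we remove the extra assumptions. A log-concave vector has a finite Laplace transform near $0$, so $X$ is integrable and centred. It lies in the linear span of the support of $Z$, and we work in that span, where $\mu$ has a density. Replacing $X$ by its conditional expectations on finite $\sigma$-fields preserves the hypothesis. So we may still assume that $X$ takes finitely many values. Write $\Lambda_X$ for its logarithmic Laplace transform.Let $Z_R$ be obtained by conditioning $Z$ on $|Z|\le R$ and then centring. Fix $0<\lambda<1$. We claim that $\Lambda_X(\lambda u)\le\Lambda_{Z_R}(u)$ for all $u$ when $R$ is large.

If not, the inequality fails along some $R_i\to\infty$ and $u_i=s_i\xi_i$, where $s_i\to s\in[0,\infty]$ and the unit vectors $\xi_i$ converge to $\xi$. Note that $Z_{R_i}\to Z$ in law. There are three cases.

If $s=0$, apply Fatou's lemma to $(e^y-1-y)/s_i^2$, where $y=\ip{u_i}{Z_{R_i}}$. This gives $\E\ip\xi Z^2\le\lambda^2\E\ip\xi X^2\le\lambda^2\E\ip\xi Z^2$.

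If $0<s<\infty$, Fatou's lemma gives $\Lambda(s\xi)\le\Lambda_X(\lambda s\xi)\le\lambda\Lambda(s\xi)$, and the middle term is finite.

If $s=\infty$, let $M=\max\ip\xi X\ge0$. For each $r>0$, convexity and Fatou's lemma give $\Lambda_X(r\xi)/r\le\Lambda(r\xi)/r\le\lambda M$. Letting $r\to\infty$ shows that $M=0$, and so $\Lambda(r\xi)=0$.

In each case $\ip\xi Z=0$ almost surely, which is impossible. This proves the claim. By the first part, $\lambda X\cx1458\,Z_R$ for all large $R$. Test this on finite maxima of affine functions, and let $R\to\infty$ and then $\lambda\to1$.
\end{proof}

\end{document}
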